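# Rapid thermalization of interacting quantum spins at fixed coupling to Hamiltonian heat baths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ interacting quantum spins, each coupled to free Bose fields at inverse temperature $\beta$. The total Hamiltonian is time independent and the baths are never reset. The spin Hamiltonian is an on-site part plus an arbitrary noncommuting $k$-body interaction of local strength at most $J_0$. This includes all $k$-local Hamiltonians at high temperature. For every system–bath coupling $0<|\lambda|\le\lambda_0$, we prove that every initial state comes within trace distance $\varepsilon$ of equilibrium in time $O(\lambda^{-2}(\log^2N+\log\varepsilon^{-1}))$. The thresholds $J_0,\lambda_0$ do not depend on $N$ or $\varepsilon$, and $J_0$ does not depend on $\lambda$. On $\mathbb Z^d$ we deduce exponential approach to equilibrium from every initial state of the infinite spin system.

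## 1. Introduction

### 1.1 The problem and previous results

Does a macroscopic interacting quantum system thermalize when it is coupled, with fixed strength, to heat baths that obey Hamiltonian dynamics? The closest known results are of three kinds.

*Systems of fixed size.* Davies [2] derived the Markov approximation. Return to equilibrium at small fixed coupling was proved by Jakšić–Pillet [3] and extended in [4–7]. In these theorems the admissible coupling depends on the system, with no uniformity in $N$.

*Many-body systems with vanishing coupling.* The best many-body result I know for a continuously coupled bath is due to Slezak, Scandi, Stilck França, Alhambra and Rouzé [9], building on [8]. At high temperature, or near an on-site Hamiltonian, they reach the Gibbs state in time $\tilde O(N^7\varepsilon^{-2})$ with coupling $\tilde O(N^{-3}\varepsilon)$. They remark that a size-independent coupling would suffice for closeness of local observables. Their method compares the true evolution with a Lindblad evolution, with an error that grows with time.

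*Engineered dynamics.* Rapid mixing of Lindbladian Gibbs samplers is known in these regimes [10–12]. With bath resets and squared coupling of order $\varepsilon/N$, Ding, Li and Zhang [13] obtain time $\tilde O(N/\varepsilon)$ for chains at any temperature. Yu, Chen and Lin [14] prepare ground states of weakly interacting fermions in polylogarithmic time without resets, using a designed time-dependent pulse.

We answer the question affirmatively at high temperature and at weak interaction, for the exact autonomous dynamics with analytic baths.

### 1.2 The model

Fix integers $\nu\ge2$ and $k,r\ge1$, a number $\beta>0$, and Hermitian $\nu\times\nu$ matrices $Y,W_1,\dots,W_r$. Let $\Lambda$ be a set of $N$ sites, each carrying $\mathbb C^\nu$. The spin Hamiltonian is
$$H=H_0+Jh,\qquad H_0=\sum_xY_x,\qquad h=\sum_{1\le|X|\le k}h_X,\qquad \max_x\sum_{X\ni x}\|h_X\|\le1,$$
where $h_X=h_X^*$ acts on $X$. No geometry is assumed.

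Each site also carries $r$ independent thermal Bose fields. In the Araki–Woods representation they act on the Fock space $\mathcal F_x$ over $\mathfrak h=L^2(\mathbb R,d\omega;\mathbb C^r)$, and the thermal state is the vacuum $|0\rangle$. The dynamics is $\tau_t=e^{it\mathbb H}(\cdot)e^{-it\mathbb H}$, where
$$\mathbb H=H+d\Gamma(\omega)+\lambda\sum_{x,\alpha}W_{x,\alpha}\big(a^*_{x,\alpha}(g)+a_{x,\alpha}(g)\big).$$
Decompose $W_\alpha=\sum_fW_\alpha(f)$ with $[Y,W_\alpha(f)]=fW_\alpha(f)$. We make two assumptions, both about a single site.

**(A1) Thermal analytic bath.** For real $\omega$, $|g(-\omega)|^2=e^{-\beta\omega}|g(\omega)|^2$. For some $\theta>0$, $g$ is analytic near the strip $|\operatorname{Im}\omega|\le\theta$ and is $O(e^{-2\beta|\operatorname{Re}\omega|})$ there.

**(A2) Fermi golden rule.** Only scalars commute with all $W_\alpha(f)$ for which $g(f)\ne0$.

For an initial spin state $\rho$, define
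$$\mathcal Z_t(A)=\langle0|\tau_t(A)|0\rangle,\qquad \operatorname{tr}\rho_tA=\operatorname{tr}\rho\,\mathcal Z_t(A).$$
The equilibrium state of the coupled system, restricted to the spins, is the mean-force Gibbs state
$$\rho_{\rm eq}=\mathcal G/\operatorname{tr}\mathcal G,\qquad \mathcal G=\langle0|e^{-\beta\mathbb H}|0\rangle .$$
We use the standard facts that $\mathbb H$ is essentially self-adjoint, and that $\mathcal G$ is a positive matrix given by its convergent Dyson series (see [4,5]). Let $\rho_\beta=e^{-\beta H}/\operatorname{tr}e^{-\beta H}$.

### 1.3 Results

Unless stated otherwise, constants depend only on $\nu,k,r,\beta,Y,W_\alpha,g,\theta$.

**Theorem 1.** *Assume (A1) and (A2). There are $J_0,\lambda_0,c,C>0$ such that, for all $\Lambda$ and $h$, all real $|J|\le J_0$ and $0<|\lambda|\le\lambda_0$, all states $\rho$ and all $t\ge0$,*
$$\|\rho_t-\rho_{\rm eq}\|_1\le\exp\big(C\log^2(2N)-c\lambda^2t\big).\tag{1}$$
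*Moreover, for $A$ supported in $X$,*
$$|\operatorname{tr}(\rho_{\rm eq}-\rho_\beta)A|\le C^{|X|}\lambda^2\|A\|,\qquad \|\rho_{\rm eq}-\rho_\beta\|_1\le C\lambda^2N.\tag{2}$$

**Theorem 2.** *Let $(h_X)$ be a finite-range interaction on $\mathbb Z^d$, normalized as above, and let $J,\lambda,c$ be as in Theorem 1. For every local $A$, the limits $\mathcal Z_t^\infty(A)=\lim_\Lambda\mathcal Z^\Lambda_t(A)$ and $\omega_{\rm eq}(A)=\lim_\Lambda\operatorname{tr}\rho^\Lambda_{\rm eq}A$ exist, and*
$$\|\mathcal Z^\infty_t(A)-\omega_{\rm eq}(A)1\|\le C'e^{-c\lambda^2t/2}\|A\|.$$
*Here $C'$ also depends on $\lambda$, $d$, the range and $|\operatorname{supp}A|$. The same bound holds in every finite volume.*

**High temperature.** Take qubits, $Y=0$, the three Pauli matrices as the $W_\alpha$, and the Ohmic bath
$$g(\omega)^2=\frac{\omega\, e^{-\beta^2\omega^2}}{1-e^{-\beta\omega}}.$$
Both assumptions hold. By scaling, the model depends only on $\beta J$, $\lambda$ and $t/\beta$. So Theorem 1 covers every $k$-local Hamiltonian once $\beta|J|$ is below a constant depending only on $k$.

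To compare with [9] on its own terms, choose $\lambda^2$ of order $\varepsilon/N$. Then (1) and (2) give $\|\rho_t-\rho_\beta\|_1\le\varepsilon$ in time $\tilde O(N/\varepsilon)$. Our bath hypotheses are not identical to those of [9]. We do not claim that $\log^2N$ is optimal, and we do not treat strong interactions at low temperature.

### 1.4 Method

Our estimates resemble those in De Roeck and Fröhlich's proof of quantum diffusion [1]. They first resum the Markovian part of the dynamics. Each remaining memory term is then controlled by one of two mechanisms: decay of the bath correlation, at a rate of order $1$, or the decoherence already produced by the bath, at a rate of order $\lambda^2$.

Here the remainder is extensive, and $J$ may be much larger than $\lambda^2$, so both mechanisms must be extensive. We extract the Markovian part by a quasi-local similarity transformation, after which the exact generator satisfies
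$$\operatorname{Re}\mathcal L\le-\tfrac\theta4\,(\text{number of bath quanta})-c\lambda^2\,(\text{number of excited sites}).$$

The complex translation in Section 2 comes from [3]. Local dressing followed by a relative bound is familiar from gap stability [15,16]. The last step is a Nash-type argument, as in [17]. A related enhanced-dissipation step is used in [13].

## 2. An exact semigroup representation

Let $\sigma=e^{-\beta H_0}/\operatorname{tr}e^{-\beta H_0}$, and give spin matrices the scalar product $\operatorname{tr}(\sigma A^*B)$. Set
$$\mathcal H_x=M_\nu(\mathbb C)\otimes\mathcal F_x,\qquad \Omega_x=1\otimes|0\rangle,\qquad p_x=|\Omega_x\rangle\langle\Omega_x|,\qquad q_x=1-p_x .$$
Write $\mathcal H_X,\Omega_X,p_X$ for tensor products over $X$, and $\mathcal N_X$ for the boson number in $X$. We omit the subscript $\Lambda$. Put $\mathcal Q=\sum_xq_x$.

For a spin matrix $A$, let $A^{\mathsf l}$ and $A^{\mathsf r}$ be left and right multiplication. Put $A(z)=e^{zH_0}Ae^{-zH_0}$ and $\hat A=A\otimes|0\rangle$. A state is represented by $\check\rho=\rho\sigma^{-1}\otimes|0\rangle$, so that $\langle\check\rho,\hat A\rangle=\operatorname{tr}\rho A$.

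Let $w=\omega+i\theta$. For $|\operatorname{Re}z|\le\beta$, suppressing the indices $x,\alpha$, define
$$c^+(z)=\int e^{zw}g(w)\,a^*(\omega)\,d\omega,\qquad c^-(z)=\int e^{zw}\,\overline{g(\bar w)}\,a(\omega)\,d\omega .$$
A contour shift and (A1) give
$$[c^-(z),c^+(z')]=D(z+z'),\qquad D(z):=\int|g(\omega)|^2e^{z\omega}d\omega=D(-\beta-z).$$
Hence $\phi(z)=c^+(z)+c^-(-z)$ commutes with $\phi'=c^+(0)+c^-(-\beta)$. Define
$$V(z)=Jh(z)^{\mathsf l}+\lambda\sum W_{x,\alpha}(z)^{\mathsf l}\phi_{x,\alpha}(z),\qquad V'=Jh^{\mathsf r}+\lambda\sum W_{x,\alpha}^{\mathsf r}\phi'_{x,\alpha},$$
$$L=\operatorname{ad}H_0+d\Gamma(\omega)+i\theta\mathcal N,\qquad K=i\big(L+V(0)-V'\big).$$

The operator $L$ is normal, and $\operatorname{Re}(iL)=-\theta\mathcal N$. Let $\mathcal D$ be its domain, with the graph norm. Algebraic identities below are understood on the core of vectors in $\mathcal D$ with finitely many bosons. There $[L,V(z)]=\partial_zV(z)$ and $[V',V(z)]=0$.

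The operator $K-iL$ is bounded relative to $(1+\mathcal N)^{1/2}$, and $\|(1+\mathcal N)^{1/2}e^{itL}\|\le C(1+t^{-1/2})$. So $K$, with domain $\mathcal D$, generates a strongly continuous semigroup given by its Dyson series.

**Lemma 1.** *For real $\lambda,J$, times $t_j\ge0$ and spin matrices $A,A_j,B_j$,*
$$\langle\check\rho,e^{t_0K}A_1^{\mathsf l}B_1^{\mathsf r}e^{t_1K}\cdots A_m^{\mathsf l}B_m^{\mathsf r}e^{t_mK}\hat A\rangle=\operatorname{tr}\rho\,\langle0|\tau_{t_0}\big(A_1\tau_{t_1}(\cdots A_m\tau_{t_m}(A)B_m\cdots)B_1\big)|0\rangle .$$
*In particular, its modulus is at most $\|A\|\prod_j\|A_j\|\|B_j\|$.*

*Proof.* Expand both sides in $\lambda$. For fixed $N$ and fixed times, the $n$th terms are $O(C^n/\sqrt{n!})$. On each side a term is a time-ordered sequence of left and right vertices, with the same spin factors. By Wick's theorem it suffices to compare the contraction of two vertices at times $s<s'$.

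On the right side, the side of the earlier vertex determines the order of the two fields. The contraction is $D(i(s'-s))$ if that vertex is a left one, and $D(-i(s'-s))$ otherwise. On the left side, the two cases give $D(i(s'-s))$ and $D(i(s'-s)-\beta)$. These agree, by the symmetry of $D$. ∎

Define a formal power series in $(\lambda,J)$ by $\partial_uE(u)=-E(u)V(\beta-u)$ and $E(0)=1$. Put $E=E(\beta)$. Comparison with the Dyson series for $\mathcal G$ gives
$$\langle\Omega,E\hat A\rangle=\operatorname{tr}(\mathcal GA)/\operatorname{tr}e^{-\beta H_0}.\tag{3}$$
This scalar series converges for all $\lambda,J$, by the same Wick estimate.

**Lemma 2.** *We have $K\Omega=0$, and $\langle\Omega|EK=0$ as a formal series.*

*Proof.* The first identity is immediate. The series $E(u)(L+V(\beta-u))$ and $(L+V(\beta))E(u)$ both solve $\partial_uU=-UV(\beta-u)$ with the same initial value, so they are equal. Hence
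$$EK=i(L+V(\beta)-V')E.$$
Finally, $\langle\Omega|L=0$, $\langle\Omega|A(\beta)^{\mathsf l}=\langle\Omega|A^{\mathsf r}$ and $\langle0|\phi(\beta)=\langle0|\phi'$. ∎

The next bound is uniform in $N$ and in time. It comes from the unitarity of the underlying dynamics.

**Lemma 3.** *Let $\lambda,J$ be real with $|\lambda|\le1$, and let $B$ be bounded on $\mathcal H_X$. For all $s,t\ge0$ and every spin matrix $A$ on $\Lambda$,*
$$|\langle\check\rho,e^{tK}Be^{sK}\hat A\rangle|\le C^{|X|}\|B\|\|A\|.$$

*Proof.* Put $u=e^{tK^*}\check\rho$ and $v=e^{sK}\hat A$. By the Dyson series, their $n$-boson components decay faster than exponentially in $n$. This justifies the rearrangements below.

For $m\in\mathbb N_0^X$, let $a^m$ be the vector-valued annihilation operator that removes $m_x$ bosons at each $x$. It takes values in $\mathfrak h^{\otimes|m|}\otimes\mathcal H$. On the sector with occupation numbers $n\in\mathbb N_0^X$, it is $\sqrt{n!/(n-m)!}$ times the natural inclusion. Let $B_{m'm}$ be the block of $B$ from sector $m$ to sector $m'$, extended by zero on nonsymmetric tensors. Then
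$$\langle u,Bv\rangle=\sum_{m,m',j\in\mathbb N_0^X}\frac{(-1)^{|j|}}{j!\sqrt{m!\,m'!}}\big\langle a^{m'+j}u,\,(B_{m'm}\otimes1)\,a^{m+j}v\big\rangle.\tag{4}$$
Indeed, when $v$ and $u$ lie in sectors $m+l$ and $m'+l$, the sum over $j$ produces $\sum_{j\le l}(-1)^{|j|}/(j!(l-j)!)=\delta_{l,0}$.

Now commute $a^m$ through the Dyson series for $v$. Each annihilator contracts with the creation part of a different vertex. Fix the times and types of these $|m|$ vertices, and resum all other vertices into propagators $e^{s_iK}$. A contraction across a time $s'$ produces a one-boson vector of norm at most $Ce^{-\theta s'}$, which is integrable in $s'$. Therefore $a^mv$ is a superposition, of total absolute weight at most $C^{|m|}$, of vectors
$$f_1\otimes\cdots\otimes f_{|m|}\otimes e^{s_0K}O_1e^{s_1K}\cdots O_{|m|}e^{s_{|m|}K}\hat A .$$
Here $\|f_i\|\le1$, and each $O_i$ is left or right multiplication by a spin matrix of norm at most one. The same holds for $a^mu$, with $K^*,O_i^*,\check\rho$ in place of $K,O_i,\hat A$.

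Insert these superpositions into (4). A partial matrix element of $B_{m'm}$ between products of the $f_i$ is an operator of norm at most $\|B\|$ on the spin matrices over $X$. Expanding in matrix units writes it as a sum of maps $A_1^{\mathsf l}B_1^{\mathsf r}$ with $\sum\|A_1\|\|B_1\|\le C^{|X|}\|B\|$. Lemma 1 then bounds (4) by
$$C^{|X|}\|B\|\|A\|\Big(\sum_{m,m',j\ge0}\frac{C^{m+m'+2j}}{j!\sqrt{m!\,m'!}}\Big)^{|X|}.\qquad∎$$

## 3. Local series

A *local series* is a family of operators $B_X^{ij}$ on $\mathcal H_X$, with $i+j\ge1$ and $1\le|X|\le k(i+j)$, such that $B^{ij}_X$ changes the boson number only by amounts in $\{-i,-i+2,\dots,i\}$. It represents the formal sum $\sum\lambda^iJ^jB^{ij}_X$. We call $i+j$ the *degree*.

For bounded operators that preserve $\mathcal D$, put $\|B\|_L=\|B\|+\|[L,B]\|$. This norm is submultiplicative, and $\|p_X\|_L=1$. Define
$$|B|_n=\sum_{i+j=n}\max_x\sum_{X\ni x}\|B_X^{ij}\|_L .$$
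The bracket of two local series assigns $[B_X,B'_{X'}]$ to the set $X\cup X'$. Only overlapping pairs contribute. A given site of $X\cup X'$ lies in $X$ or in $X'$, and summing over these two cases gives
$$|[B,B']|_n\le2kn\sum_{m=1}^{n-1}|B|_m|B'|_{n-m}.\tag{5}$$

A piecewise continuous family $G(s)$ of local series is *admissible* if $|G(s)|_n\le C^n$ for all $n$ and $s$. For complex $\lambda,J$ in a polydisc independent of $N$, its sum converges in $\|\cdot\|_L$. The solution of $\partial_sT=TG$ with $T(0)=1$, and its inverse, are then analytic in this polydisc as bounded operators on both $\mathcal H$ and $\mathcal D$.

**Lemma 4.** *Let $T=T(4)$ for an admissible family on $[0,4]$.*

*(a) If $B$ is bounded on $\mathcal H_X$, the coefficient of $\lambda^iJ^j$ in $T^{\mp1}BT^{\pm1}$ is a sum of operators on sets of size at most $|X|+k(i+j)$. Their norms sum to at most $C^{|X|+i+j}\|B\|$.*

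*(b) The Taylor series of $T^{-1}KT-iL$ is a local series $(\mathcal L_X^{ij})$ with*
$$\max_x\sum_{X\ni x}\|\mathcal L_X^{ij}(1+\mathcal N_X)^{-1/2}\|\le C^{i+j}.$$

*Proof.* (a) Use
$$T^{-1}BT=\sum_{l\ge0}\int_{0<s_1<\dots<s_l<4}[\cdots[B,G(s_1)],\dots,G(s_l)]\,ds$$
and the analogous formula for $TBT^{-1}$. In total degree $n$, each new support must meet a set of at most $|X|+kn$ sites. There are at most $2^n$ ways to distribute the degree. The sum of the norms is thus at most
$$\|B\|(2C)^n\sum_l\frac{(8(|X|+kn))^l}{l!}.$$

(b) Apply the same expansion to $K$. For the term $iL$, the first commutator is controlled by $\|\cdot\|_L$. All other terms of $K$ have degree one. Counting supports as in (5) costs at most $(2kn)^l$, and $\sum_l(8kn)^l/l!=e^{8kn}$.

Each product in a nested commutator contains at most one field operator, which is bounded relative to $(1+\mathcal N_X)^{1/2}$. If $B$ changes the boson number by at most $n$, decomposing it according to this change gives
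$$\|(1+\mathcal N_X)^{1/2}B(1+\mathcal N_X)^{-1/2}\|\le(2n+1)\sqrt{1+n}\,\|B\|.$$
Apply this once, to the product of the factors to the right of the field. The polynomial loss is absorbed in $C^n$. ∎

## 4. The similarity transformation

We construct $T=T_1T_2S$ from three admissible flows, of lengths $1$, $2$ and $1$.

### 4.1 Making the spin dynamics unitary

For $u\in[0,1]$ let $G_1(u)=\frac{\beta J}2h(-\beta u/2)^{\mathsf r}$. Its flow ends at
$$T_1=(e^{-\beta H_0/2}e^{\beta H/2})^{\mathsf r}.$$
For real $J$,
$$\operatorname{tr}(\sigma A^*B)=\operatorname{tr}\big(e^{-\beta H}(T_1A)^*(T_1B)\big)/\operatorname{tr}e^{-\beta H_0}.\tag{6}$$
Consequently $T_1^{-1}(\operatorname{ad}H)T_1$ is self-adjoint.

### 4.2 Moving both null vectors to $\Omega$

Define local series of degree one by
$$F(s)=\begin{cases}-\beta V(\beta-\beta s),&0\le s\le1,\\ G_1(s-1),&1<s\le2,\end{cases}\qquad \tilde F(s)_X=J\,\big(F(s)^{01}_X\big)^*.$$
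Solve $\partial_s\langle\eta|=\langle\eta|F$ and $\partial_s\zeta=\tilde F\zeta$ as formal series, both starting at $\Omega$. Then $\langle\eta(2)|=\langle\Omega|ET_1$. For real $J$, $\zeta(2)$ is the adjoint of this functional at $\lambda=0$. By (3) and (6), $\zeta(2)=T_1^{-1}\Omega$.

**Lemma 5.** *There is an admissible flow on $[0,2]$ whose endpoint $T_2$ satisfies*
$$T_1T_2\Omega=c_1\Omega,\qquad \langle\Omega|(T_1T_2)^{-1}=c_2\langle\Omega|E\tag{7}$$
*for scalar formal series $c_1,c_2$ with constant term one. At $\lambda=0$ and real $J$, $T_2$ is unitary and commutes with $d\Gamma(\omega)$ and $\mathcal N$. At $J=0$, it is a tensor product of identical one-site operators that do not depend on $\Lambda$ or $h$.*

*Proof.* Define local series recursively in the degree by
$$B(u,s)=F(s)+\int_0^u[B(v,s),G(v)]\,dv,\qquad \tilde B(u,s)=\tilde F(s)+\int_0^u[\tilde B(v,s),G(v)]\,dv,$$
$$G(s)_X=\tilde B(s,s)_X\,p_X-p_X\,B(s,s)_X .$$

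*Convergence.* The only unbounded terms are the one-site field terms $\Phi_x=F(s)^{10}_{\{x\}}$. We have $\|p_x\Phi_x\|_L\le C$.

A term $G_X$ of degree $m$ has rank at most two on $\mathcal H_X$. Its range, and that of its adjoint, lie in $\{\mathcal N_X\le m\}$. By Cauchy–Schwarz,
$$\sum_{x\in X}\|\Phi_xG_X\|\le C\sum_{x\in X}\|(1+\mathcal N_x)^{1/2}G_X\|_{\rm HS}\le C\sqrt{|X|(|X|+m)}\,\|G_X\|_{\rm HS}\le C'm\|G_X\|.$$
The same estimate holds for the reversed products. It also holds with $[L,\Phi_x]$ in place of $\Phi_x$, or $[L,G_X]$ in place of $G_X$, since these have the same form. Thus (5) remains valid for $[F,G]$ and $[\tilde F,G]$, with $|F|_1$ and $|\tilde F|_1$ replaced by a constant $b_1$. Enlarge $b_1$ so that $|G|_1\le2b_1$.

Put $b_n=8k\sum_{m=1}^{n-1}b_mb_{n-m}$ for $n\ge2$. We claim that, for $n\ge2$,
$$|B(u,s)|_n,\ |\tilde B(u,s)|_n\le b_nu^{n-1},\qquad |G(s)|_n\le2b_ns^{n-1}.$$
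By induction, (5) bounds the integrands by $4kn\,v^{n-2}\sum_mb_mb_{n-m}$. Integrating and using $n/(n-1)\le2$ proves the claim. The Catalan recursion gives $b_n\le(32k)^{n-1}b_1^n$, so $G$ is admissible.

*Null vectors.* Let $T_2(s)$ be the flow of $G$. The sum of $B(s,s)$ is $T_2(s)^{-1}F(s)T_2(s)$, and similarly for $\tilde B$. For every $O$ on $\mathcal H_X$ we have $p_XO\Omega=\langle\Omega,O\Omega\rangle\Omega$, and similarly for bras. Hence
$$\partial_s\,T_2\Omega=\big(\tilde F-\langle\Omega,B(s,s)\Omega\rangle\big)T_2\Omega,$$
$$\partial_s\langle\Omega|T_2^{-1}=\langle\Omega|T_2^{-1}\big(F-\langle\Omega,\tilde B(s,s)\Omega\rangle\big).$$
Up to scalar terms, these are the equations for $\zeta$ and $\eta$. This proves (7).

*Special cases.* At $\lambda=0$, induction on the degree gives $B_X=\tilde B_X^*$ and $G_X^*=-G_X$. All these terms are built from spin operators and the $p_X$, so they commute with $d\Gamma(\omega)$ and $\mathcal N$. At $J=0$, the recursion takes place separately at each site. ∎

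By Lemma 2 and (7), every Taylor coefficient of $(T_1T_2)^{-1}KT_1T_2$ annihilates $\Omega$ on both sides.

### 4.3 Extracting the Markov generator

In this subsection we work at one site, with $J=0$, and drop the site index. Thus $K=K_0+\lambda K_1$ with $K_0=iL$. Let $P$ be the zero-boson projection. Decompose $P=\sum_eP_e$ according to the eigenvalues $e$ of $\operatorname{ad}Y$. On the range of $P^\perp$, the operator $ie-K_0$ has an inverse of norm at most $1/\theta$. Let $R_e$ be this inverse, extended by zero.

Write $T_2^{-1}KT_2=K_0+\lambda K_1'+O(\lambda^2)$. By parity, $PK_1'P=0$. Set
$$s_1=\sum_e\big(R_eK_1'P_e-P_eK_1'R_e\big),\qquad\text{so that}\qquad [K_0,s_1]=-K_1'P-PK_1'.$$
Let $K_2'$ be the coefficient of $\lambda^2$ in $e^{-\lambda s_1}T_2^{-1}KT_2e^{\lambda s_1}$. Set
$$s_2=\sum_{e\ne e'}\frac{P_eK_2'P_{e'}}{i(e'-e)},\qquad S=e^{\lambda s_1+\lambda^2s_2}.$$
Both $s_1$ and $s_2$ have finite $\|\cdot\|_L$ norm and annihilate $\Omega$ on both sides. Write
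$$(T_2S)^{-1}KT_2S=K_0+\lambda\tilde K_1+\lambda^2\tilde K_2+\cdots.$$
By construction, $\tilde K_1=P^\perp\tilde K_1P^\perp$, and $M=P\tilde K_2P$ commutes with every $P_e$.

**Lemma 6.** *There is $\gamma_0>0$ such that, for small real $\lambda$,*
$$-\theta\mathcal N+\operatorname{Re}(\lambda\tilde K_1+\lambda^2\tilde K_2)\le-\tfrac\theta2\mathcal N-\gamma_0\lambda^2q .$$

*Proof.* Write $T_2S=1+\lambda u_1+\lambda^2u_2+\cdots$ and compare coefficients:
$$K_1+[K_0,u_1]=\tilde K_1,\qquad K_1u_1+[K_0,u_2]=u_1\tilde K_1+\tilde K_2 .$$
Since $\tilde K_1P=0$ and $Pu_1P=0$, the first equation gives $u_1P_e=R_eK_1P_e$. The second then gives $M=\sum_eP_eK_1R_eK_1P_e$.

Insert $R_e=\int_0^\infty e^{t(K_0-ie)}P^\perp dt$. Put $\Gamma(f)=\int_0^\infty e^{itf}D(it)\,dt$, so that $\operatorname{Re}\Gamma(f)=\pi|g(-f)|^2$. Writing $U=W_\alpha(f)$, we obtain
$$MA=\sum_{\alpha,f}\Big(\Gamma(f)\,U^*[A,U]+\overline{\Gamma(f)}\,[U^*,A]\,U\Big).$$
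This is the Davies generator. It satisfies
$$M(A^*A)-A^*MA-(MA)^*A=2\pi\sum_{\alpha,f}|g(-f)|^2\,[U,A]^*[U,A].$$
Since $\langle\Omega|M=0$, taking the expectation in $\sigma$ yields
$$\operatorname{Re}\langle\hat A,M\hat A\rangle=-\pi\sum_{\alpha,f}|g(-f)|^2\operatorname{tr}\big(\sigma[U,A]^*[U,A]\big).$$
By (A2) this vanishes only for scalar $A$. So for some $\gamma_0>0$,
$$\operatorname{Re}M\le-2\gamma_0(P-p)\le-2\gamma_0(q-\mathcal N).$$

For a vector $\xi$, put $\mathfrak a^2=\langle\xi,(q+\mathcal N)\xi\rangle$ and $\mathfrak b^2=\langle\xi,\mathcal N\xi\rangle$. Suppose that $O=qOq$ and $\|O(1+\mathcal N)^{-1/2}\|\le1$. Then
$$|\langle\xi,O\xi\rangle|\le\mathfrak a^2,\qquad\text{and}\qquad|\langle\xi,O\xi\rangle|\le3\mathfrak a\mathfrak b\quad\text{if }POP=0.\tag{8}$$
The second bound follows by writing $O=P^\perp O+POP^\perp$ and using $P^\perp\le\mathcal N$.

Hence $|\langle\xi,(\tilde K_2-M)\xi\rangle|\le C\mathfrak a\mathfrak b\le\gamma_0\mathfrak a^2+C'\mathfrak b^2$. Also $|\langle\xi,\tilde K_1\xi\rangle|\le C\mathfrak b^2$. The form in the lemma is therefore at most $(-\theta+C|\lambda|)\mathcal N-\gamma_0\lambda^2q$. ∎

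## 5. The extensive dissipation inequality

Return to $\Lambda$, and let $S$ be the tensor product of the one-site operators just constructed. Put
$$T=T_1T_2S,\qquad \mathcal L=T^{-1}KT .$$
By analyticity, $\mathcal L$ annihilates $\Omega$ on both sides, and $T\Omega$ is a nonzero multiple of $\Omega$. Rescale $T$ so that $T\Omega=\Omega$. This does not affect any conjugation.

By (7),
$$\langle\Omega,T^{-1}\hat A\rangle\langle\Omega,E\Omega\rangle=\langle\Omega,E\hat A\rangle\langle\Omega,T^{-1}\Omega\rangle$$
as power series, all of which converge. So for small real $\lambda,J$, (3) gives
$$\langle\Omega,T^{-1}\hat A\rangle=\operatorname{tr}\rho_{\rm eq}A.\tag{9}$$

**Proposition 7.** *There are $J_0,\lambda_0>0$ such that, for real $|J|\le J_0$ and $|\lambda|\le\lambda_0$, and all $\xi\in\mathcal D$,*
$$\operatorname{Re}\langle\xi,\mathcal L\xi\rangle\le-\tfrac\theta4\langle\xi,\mathcal N\xi\rangle-\gamma\langle\xi,\mathcal Q\xi\rangle,\qquad\gamma:=\gamma_0\lambda^2/2 .$$

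*Proof.* Split the Taylor series as
$$\mathcal L=\mathcal L|_{\lambda=0}+\sum_x(\lambda\tilde K_1+\lambda^2\tilde K_2)_x+\sum_{(i,j)\in I}\lambda^iJ^j\mathcal L^{ij},\tag{10}$$
where $I=\{i\ge1,\,j\ge1\}\cup\{i\ge3,\,j=0\}$ and $\mathcal L^{ij}=\sum_X\mathcal L^{ij}_X$.

By Section 4.1 and Lemma 5, $\operatorname{Re}\mathcal L|_{\lambda=0}=-\theta\mathcal N$ exactly. This is why $J$ need not be small compared with $\lambda^2$. By Lemma 6, the real part of the first two terms of (10) is at most $-\frac\theta2\mathcal N-\gamma_0\lambda^2\mathcal Q$.

Fix $(i,j)\in I$ and put $n=i+j$. The operator $\mathcal L^{ij}$ annihilates $\Omega$ on both sides. We first arrange that each local term does so. Decompose
$$\mathcal L_X^{ij}\Omega_X=\sum_{Z\subset X}v_{X,Z}\otimes\Omega_{X\setminus Z},\qquad(\mathcal L_X^{ij})^*\Omega_X=\sum_{Z\subset X}v'_{X,Z}\otimes\Omega_{X\setminus Z},$$
with $v_{X,Z},v'_{X,Z}\in\bigotimes_{z\in Z}q_z\mathcal H_z$. By orthogonality, $\sum_Xv_{X,Z}=\sum_Xv'_{X,Z}=0$ for each $Z$. Hence the operators
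$$O_X=\mathcal L_X^{ij}-\langle\Omega,\mathcal L^{ij}_X\Omega\rangle-\sum_{\emptyset\ne Z\subset X}\big(|v_{X,Z}\rangle\langle\Omega_Z|+|\Omega_Z\rangle\langle v'_{X,Z}|\big)\otimes1_{X\setminus Z}$$
still sum to $\mathcal L^{ij}$. They satisfy $O_Xp_X=p_XO_X=0$ and have boson parity $(-1)^i$.

There are at most $2^{kn}$ sets $Z$, and $(\mathcal L_X^{ij})^*\Omega_X$ contains at most $n$ bosons. Lemma 4(b) therefore gives
$$\max_x\sum_{X\ni x}\|O_X(1+\mathcal N_X)^{-1/2}\|\le C^n.$$

The bounds (8) hold on $\mathcal H_X$, with $1-p_X\le\sum_{x\in X}q_x$ in place of $q$. For odd $i$, the zero-boson block of $O_X$ vanishes. Now let $\mathfrak a^2=\langle\xi,(\mathcal Q+\mathcal N)\xi\rangle$ and $\mathfrak b^2=\langle\xi,\mathcal N\xi\rangle$. Summing over $X$ with Cauchy–Schwarz gives
$$|\langle\xi,\mathcal L^{ij}\xi\rangle|\le C^{n}\begin{cases}\mathfrak a^2,&i\text{ even},\\ \mathfrak a\mathfrak b,&i\text{ odd}.\end{cases}$$
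The last sum in (10) thus contributes at most
$$C(|J|+\lambda^2)\big(\lambda^2\mathfrak a^2+|\lambda|\mathfrak a\mathfrak b\big)\le C'(|J|+\lambda^2)\langle\xi,(\lambda^2\mathcal Q+\mathcal N)\xi\rangle .$$
Choose $J_0,\lambda_0$ small enough for all preceding steps, and such that $C'(J_0+\lambda_0^2)\le\min(\theta/4,\gamma_0/2)$. ∎

## 6. Proof of Theorem 1

Let $\|A\|\le1$, and set
$$\psi(t)=T^*e^{tK^*}\check\rho,\qquad\chi(t)=T^{-1}e^{tK}\hat A .$$
These vectors solve $\psi'=\mathcal L^*\psi$ and $\chi'=\mathcal L\chi$. Their components along $\Omega$ are constant, and equal $1$ and $\operatorname{tr}\rho_{\rm eq}A$ respectively, by (9). Let $\perp$ denote the component orthogonal to $\Omega$. Lemma 1 gives
$$\operatorname{tr}(\rho_{2t}-\rho_{\rm eq})A=\langle\psi^\perp(t),\chi^\perp(t)\rangle.\tag{11}$$

Since $\mathcal Q$ is bounded, Proposition 7 shows that $\mathcal L+\gamma\mathcal Q$ generates a contraction semigroup. So does its adjoint. For both $\xi=\psi$ and $\xi=\chi$, therefore,
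$$\frac d{dt}\|\xi^\perp\|^2\le-2\gamma\langle\xi,\mathcal Q\xi\rangle\le-2\gamma\|\xi^\perp\|^2.\tag{12}$$
In particular, $\psi(t)\to\Omega$. The initial norms can be exponentially large in $N$. We show that a large norm forces many excited sites, and hence faster decay.

**Step 1: local components are bounded.** We claim that, for some $C_1\ge1$, all nonempty $X$ and all $t\ge0$,
$$\|p_{\Lambda\setminus X}\,\xi(t)\|\le C_1^{|X|}\qquad(\xi=\psi,\chi).\tag{13}$$
For $B$ bounded on $\mathcal H_X$, expand $TBT^{-1}$ by Lemma 4(a) and apply Lemma 3 to each term. After decreasing $J_0,\lambda_0$, the resulting series converges geometrically and gives
$$|\langle\psi(t),B\chi(s)\rangle|=|\langle\check\rho,e^{tK}\,TBT^{-1}e^{sK}\hat A\rangle|\le C_1^{|X|}\|B\|.$$
Let $v\in\mathcal H_X$ be a unit vector. Taking $A=1$, so that $\chi=\Omega$, and $B=|v\rangle\langle\Omega_X|$ proves (13) for $\psi$. Taking $B=|\Omega_X\rangle\langle v|$ and letting $t\to\infty$ proves it for $\chi$.

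**Step 2: accelerated decay.** Put $\ell=\log(4C_1^2N)$. By (13), for every integer $m\ge0$,
$$\|\mathbf 1(1\le\mathcal Q\le m)\,\xi\|^2\le\sum_{j=1}^m\binom NjC_1^{2j}\le\tfrac12e^{\ell m}.$$
Let $y(t)=\log\|\xi^\perp(t)\|^2$. While $y\ge0$, choose $m=\lfloor y/\ell\rfloor$. At least half of $\|\xi^\perp\|^2$ then lies in the subspace $\mathcal Q\ge m+1$. So (12) gives
$$y'\le-\gamma y/\ell .$$
Taking $X=\Lambda$ in (13) gives $y(0)\le\ell N$. Hence $y(t_1)\le1$ at time $t_1=(\ell/\gamma)\log(\ell N)$. By (12),
$$\|\xi^\perp(t)\|^2\le e^{1-2\gamma(t-t_1)}\qquad(t\ge t_1).$$
Insert this into (11) and take the supremum over $A$. For $t\ge2t_1$ we obtain
$$\|\rho_t-\rho_{\rm eq}\|_1\le\exp\big(1+2\ell\log(\ell N)-\gamma t\big).$$
For $t<2t_1$ the right side exceeds $2$, so the bound is trivial. This proves (1), with $c=\gamma_0/2$.

**Step 3: the equilibrium state.** By (9), $\operatorname{tr}\rho_{\rm eq}A=\langle\Omega,T^{-1}A^{\mathsf l}T\Omega\rangle$. Expand by Lemma 4(a). Odd powers of $\lambda$ vanish by boson parity, and the value at $\lambda=0$ is $\operatorname{tr}\rho_\beta A$. The remaining terms sum to at most $C^{|X|}\lambda^2\|A\|$.

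For the trace norm, expand $\mathcal G$ in $\lambda$ around $e^{-\beta H}$. The term of order $2n$ has $(2n-1)!!$ pairings and a time simplex of volume $\beta^{2n}/(2n)!$. Each pair carries one sum over $(x,\alpha)$ and a bounded value of $D$ on $[-\beta,0]$. By Hölder's inequality, each product of spin matrices has trace norm at most $C^n\operatorname{tr}e^{-\beta H}$. Hence
$$\|\mathcal G-e^{-\beta H}\|_1\le(e^{C\lambda^2N}-1)\operatorname{tr}e^{-\beta H}.$$
Normalizing proves the second bound in (2) when $\lambda^2N$ is small. Otherwise that bound is trivial. ∎

## 7. Proof of Theorem 2

Regard a spin together with its baths as one site. The unbounded terms of $\mathbb H$ are then on-site.

We use the Lieb–Robinson bound for bounded finite-range interactions with arbitrary self-adjoint on-site terms [18], in the following form. If $A$ is supported in $X\subset\Lambda$ and $\Lambda_R=\{y\in\Lambda:\operatorname{dist}(y,X)\le R\}$, then
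$$\|\tau_t^\Lambda(A)-\tau_t^{\Lambda_R}(A)\|\le C|X|\|A\|e^{v|t|-R}.\tag{14}$$
Here $C$ and $v$ depend only on $d$, the range and the interaction bound. In particular, $\mathcal Z_t^\Lambda(A)$ converges in norm as $\Lambda\uparrow\mathbb Z^d$.

We may assume $\|A\|\le1$, $\gamma\le1$ and $t\ge1$. Put $R=(2v+1)t$ and $m_t=\operatorname{tr}\rho_{\rm eq}^{\Lambda_R}A$. Since $|\Lambda_R|\le C|X|t^d$, Theorem 1 and (14) give, for all $t'\in[t,2t]$,
$$\|\mathcal Z^\Lambda_{t'}(A)-m_t1\|\le C|X|e^{-t}+2\exp\big(C\log^2(C|X|t^d)-\gamma t\big)\le C''e^{-\gamma t/2}.$$
The constant $C''$ depends on $\lambda$ and $|X|$, but not on $\Lambda$.

Comparing the estimates for $t$ and $2t$ at their common time $2t$ gives $|m_t-m_{2t}|\le2C''e^{-\gamma t/2}$. For large $j$, $m_{2^jt}=\operatorname{tr}\rho^\Lambda_{\rm eq}A$. Summing over these dyadic times yields
$$\|\mathcal Z_t^\Lambda(A)-(\operatorname{tr}\rho_{\rm eq}^\Lambda A)1\|\le C'e^{-\gamma t/2},$$
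uniformly in $\Lambda$.

Since $\mathcal Z_t^\Lambda(A)$ converges for each $t$, and the right side tends to zero as $t\to\infty$, the numbers $\operatorname{tr}\rho^\Lambda_{\rm eq}A$ converge as well. Passing to the limit proves the theorem. ∎
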